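# Sweepouts by Cycles Can Be Arbitrarily Smaller than Fibres of Maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** A closed Riemannian $n$-manifold can be swept out in codimension two by the fibres of a map to the plane, or by a two-parameter family of cycles. The first choice defines Gromov's waist, and the second defines the Almgren–Pitts width. We show that the waist is not bounded by any multiple of the width, in any dimension $n\ge 3$. For $n\ge4$, the ratio is unbounded in every conformal class on every closed manifold. The lower bound holds for all continuous maps and comes from a quadratic relation between the winding numbers around two points. The small sweepout is a signed sum of the fibres of three maps.

We also answer a question of Hume. For every $q\ge3$, we construct a bounded degree complex with linear topological overlap for maps to $\mathbb R^q$ whose $q$-skeleton has bounded overlap.

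## 1 Introduction

**Context.** Let $(M,g)$ be a closed connected Riemannian $n$-manifold. There are two standard min-max measures of its size in codimension two. The *waist* is
$$\operatorname{waist}(M,g)=\inf_{F:M\to\mathbb R^2}\ \sup_{p\in\mathbb R^2}\ \mathcal H^{n-2}_g\big(F^{-1}(p)\big),$$
where $F$ ranges over continuous maps and $\mathcal H^{n-2}_g$ is Hausdorff measure. The *width* is the infimum, over all families of $(n-2)$-cycles that sweep out $M$, of the largest mass of a cycle in the family. Both definitions make sense in every codimension. The width is the quantity from which Almgren–Pitts theory produces stationary varifolds [2, 15]. Both have been studied extensively as geometric invariants [1, 7, 8, 9, 10].

The fibres of a generic map form a sweepout. For this reason, many lower bounds for fibres are proved as lower bounds for sweepouts [7, 8, 10]. The cycles of a general sweepout may intersect each other, while fibres cannot; see [1, 14] for discussions of this distinction. In codimension one the extra freedom gains nothing: Chambers and Liokumovich [3] showed that a sweepout can be made nested at an arbitrarily small cost. In higher codimension it was, to our knowledge, unknown whether the waist is at most a dimensional constant times the width.

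The combinatorial counterpart of the waist is *topological overlap*, which counts the simplices met by a fibre of a map to $\mathbb R^q$ [4, 8]. The homological lower bounds for it involve only the $q$-skeleton. Hume [12] proved that the overlap profile of a bounded degree complex is determined by its $q$-skeleton for $q=1,2$. He asked whether this can fail for larger $q$.

**Our contributions.** For every $n\ge3$ and $\Lambda>0$, we construct a closed Riemannian $n$-manifold with
$$\operatorname{waist}\ge1\qquad\text{and}\qquad\operatorname{width}\le1/\Lambda .$$
For $n\ge4$, the manifold and the conformal class can be prescribed (Theorem 4.5). In particular, there are examples conformal to the round sphere. For $n=3$, the topology of our examples depends on $\Lambda$ (Theorem 5.2). We also answer Hume's question for every $q\ge3$ (Theorem 6.2).

The separation of waist and width has two ingredients.

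- We test a map with two fibres at once. If a torus avoids the fibres over $p$ and $p'$, the winding numbers of its two generators around $p$ and $p'$ form a singular matrix. We attach tori to pairs of triangles in a complete graph, and show that for some $p,p'$ a constant fraction of these matrices is nonsingular. A commutator relation was used for a related purpose by Freedman, Krushkal and Teichner [6], who showed that van Kampen's obstruction is incomplete in $\mathbb R^4$.
- Cycles can be subtracted, and this lets them avoid the quadratic relation. A map $d$ defined on two circles with a common point $u$ extends to their product as the formal sum $[d(s)]+[d(t)]-[d(u)]$. This extension covers no new points of the plane.

**Outline.** Section 2 collects the background. Section 3 proves a statement about winding numbers of random triangles. Section 4 treats dimensions $n\ge4$, and Section 5 treats dimension three. Section 6 deals with topological overlap, and we conclude in Section 7.

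## 2 Preliminaries

In Sections 4 and 5, constants hidden in $O(\cdot)$ depend only on $n$ unless stated otherwise. PL maps on a smooth manifold are taken with respect to a smooth triangulation. We write $N_r(A)$ for the closed $r$-neighbourhood of $A$.

**Sweepouts.** We use flat cycles, with integer coefficients if $M$ is oriented and with $\mathbb Z_2$ coefficients otherwise. Consider a family $(z_p)_{p\in\mathbb R^2}$ of $(n-2)$-cycles that is continuous in the flat topology and vanishes for large $|p|$. Almgren's construction [2] (see also [10, Section 1]) assigns to it a class in $H_n(M)$. One takes a fine grid, fills the boundaries of its cells inductively by small chains, and adds up the chains assigned to the squares. This assignment is additive in the family. The family is a *sweepout* if its class is the fundamental class.

**Lemma 2.1.** *Let $F:M\to\mathbb R^2$ be PL and of rank two on every $n$-simplex. Then its generic fibres extend to a sweepout $p\mapsto\langle F,p\rangle$ of bounded mass. If $F_1,F_2,F_3$ are three such maps, then*
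$$z_p=\langle F_1,p\rangle+\langle F_2,p\rangle-\langle F_3,p\rangle$$
*is a sweepout, and $\sup_p\operatorname{mass}(z_p)$ may be computed over generic $p$.*

*Proof.* Call $p$ generic if it is not in the image of a simplex on which $F$ has rank less than two. Generic fibres are polyhedral cycles of bounded mass, cooriented by $F$. For a segment $[p,p']$ in general position, the difference of the fibres over its ends bounds $F^{-1}([p,p'])$. By the rank condition, the volume of this chain is at most $C_F|p-p'|$. Hence the family extends continuously to all $p$.

The preimages of the cells of a fine generic grid can serve as Almgren's fillings, and the preimages of the squares add up to $M$. The claims about $z_p$ follow from additivity and from lower semicontinuity of mass. ∎

These cycles consist of a bounded number of convex polytopes. In particular, they have no concentration of mass.

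**Winding numbers.** For a loop $\gamma$ in $\mathbb R^2\setminus\{p\}$, let $w_p(\gamma)$ be its winding number around $p$.

**Lemma 2.2.** *Suppose that a torus is mapped to $\mathbb R^2\setminus\{p,p'\}$, and let $\gamma,\gamma'$ be the images of its two generators. Then*
$$w_p(\gamma)\,w_{p'}(\gamma')=w_{p'}(\gamma)\,w_p(\gamma').\tag{1}$$

*Proof.* The two loops commute in the free group $\pi_1(\mathbb R^2\setminus\{p,p'\})$. They are therefore powers of a common element. ∎

**Thickening compact sets.** The following consequence of compactness is used several times.

**Lemma 2.3.** *For every finite family of compact subsets of $\mathbb R^q$ there is an $\eta>0$ with the following property. If some members of the family all come within distance $\eta$ of one point, then they have a point in common.*

## 3 Random triangles in the plane

Let $\Omega$ be a probability space. Suppose that we are given points $x_a\in\mathbb R^2$ for $a\in\Omega$, and paths $\gamma_{ab}$ from $x_a$ to $x_b$ that depend measurably on $(a,b)$. We assume that

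- all paths lie in one bounded disc centred at the origin;
- $\gamma_{ba}$ is the reverse of $\gamma_{ab}$;
- for each fixed $p$, the path $\gamma_{ab}$ almost surely avoids $p$.

Throughout, $a,b,c,b',c'$ are independent samples from $\Omega$, and $\gamma_{abc}$ is the loop $\gamma_{ab}\gamma_{bc}\gamma_{ca}$.

We measure angles in full turns. Let $\theta_p(a)\in\mathbb R/\mathbb Z$ be the angle of $x_a-p$, and let $\alpha_p(a,b)\in\mathbb R$ be the total change of angle around $p$ along $\gamma_{ab}$. A *lift at $p$* is a measurable function $\varphi:\Omega\to\mathbb R$ that is almost everywhere congruent to $\theta_p$. Its *defect* is
$$\Pr\big[\alpha_p(a,b)\ne\varphi(b)-\varphi(a)\big].$$
Let $D(p)$ be the infimum of the defects of all lifts at $p$. Outside the disc that contains the paths, $D=0$.

**Lemma 3.1.** *The function $D$ is continuous.*

*Proof.* Let $\lambda_{py}(a)\in(-\frac12,\frac12]$ be congruent to $\theta_y(a)-\theta_p(a)$. If $\gamma_{ab}$ avoids a disc $U$ that contains $p$ and $y$, then
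$$\alpha_y(a,b)=\alpha_p(a,b)+\lambda_{py}(b)-\lambda_{py}(a).$$
So $\varphi\mapsto\varphi+\lambda_{py}$ is a bijection from the lifts at $p$ to the lifts at $y$, and it changes the defect by at most $\Pr[\gamma_{ab}\text{ meets }U]$. This probability tends to zero as $U$ shrinks to $p$. ∎

The next lemma is a version of Gromov's overlap theorem for the complete complex [8]. We give a direct proof of the form that we need.

**Lemma 3.2.** *There is a point $p$ with $D(p)\ge1/20$.*

*Proof.* Let $\varphi,\psi$ be lifts at the same point, both of defect less than $1/10$. The integer-valued function $k=\varphi-\psi$ satisfies
$$\sum_j\Pr[k=j]^2=\Pr[k(a)=k(b)]>\tfrac45 .$$
So $k$ takes one value with probability greater than $4/5$. Denote this value by $[\varphi-\psi]$. Three events of probability greater than $4/5$ intersect, so $[\varphi-\psi]+[\psi-\chi]=[\varphi-\chi]$ for any three such lifts.

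Suppose that $D<1/20$ everywhere. For each $p$, choose a lift $\varphi_p$ of defect less than $1/20$. Choose also an open disc $U_p$ around $p$ that $\gamma_{ab}$ meets with probability less than $1/20$. For $y\in U_p$, the function $\varphi_p^y=\varphi_p+\lambda_{py}$ is a lift at $y$ of defect less than $1/10$.

If $x_a\notin U_p\cup U_{p'}$, the integer $\varphi_p^y(a)-\varphi_{p'}^y(a)$ is continuous in $y\in U_p\cap U_{p'}$, and hence constant. This condition on $a$ holds with probability greater than $9/10$. Therefore $[\varphi_p^y-\varphi_{p'}^y]$ does not depend on $y$. These integers form a Čech $1$-cocycle of the cover $(U_p)$. Since the plane is simply connected, we can add integers to the $\varphi_p$ so that the cocycle vanishes.

Now identify the plane with $\mathbb C$ and let $y(s)=Re^{2\pi is}$, with $R$ large and $0\le s\le1$. The function
$$\psi_s(a)=s+\tfrac12+\tfrac1{2\pi}\operatorname{Arg}\big(1-x_a/y(s)\big)$$
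is a lift at $y(s)$ of defect zero. The integer $[\psi_s-\varphi_p^{y(s)}]$ is the same for all $p$ with $y(s)\in U_p$. By the preceding argument, it is locally constant in $s$. This contradicts $\psi_1=\psi_0+1$. ∎

**Lemma 3.3.** *There are distinct points $p,p'$ such that the loops $\gamma=\gamma_{abc}$ and $\gamma'=\gamma_{ab'c'}$ violate (1) with probability at least $1/4800$.*

*Proof.* Let $s_p(a)=\Pr_{b,c}[w_p(\gamma_{abc})\ne0]$. For almost every $a$, the function $b\mapsto\alpha_p(a,b)$ is a lift up to an additive constant, and the defect of this lift is $s_p(a)$. Conversely, if a lift is correct on all three sides of $\gamma_{abc}$, then $w_p(\gamma_{abc})=0$. Hence
$$s_p(a)\ge D(p)\quad\text{almost surely},\qquad\mathbb E\,s_p(a)\le3D(p).$$

By Lemmas 3.1 and 3.2, we can choose $p,p'$ with $D(p)\ge1/20$ and $D(p')=1/120$. Equation (1) fails whenever
$$w_{p'}(\gamma)\ne0,\qquad w_p(\gamma')\ne0,\qquad w_{p'}(\gamma')=0 .$$
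Given $a$, the two loops are independent. So this event has probability at least
$$\mathbb E\Big[s_{p'}(a)\max\big(s_p(a)-s_{p'}(a),0\big)\Big]\ge\frac1{120}\Big(\frac1{20}-\frac3{120}\Big)=\frac1{4800}.\qquad∎$$

## 4 Manifolds of dimension at least four

Fix a closed connected manifold $(M,g_0)$ of dimension $n\ge4$, and an integer $m\ge10^5$. Choose a coordinate ball $P\subset M$ on which $g_0$ is $2$-bi-Lipschitz to the Euclidean metric. Let $h:P\to\mathbb R^2$ be the projection to the first two coordinates. We call its fibres *vertical planes*. Neighbourhoods in $P$ are Euclidean.

### 4.1 The complex

Let $G$ be the complete graph on $\{1,\dots,m\}$. A *bowtie* $\beta=(u,v,w,v',w')$ is an ordered tuple of five distinct vertices. It determines two triangular cycles $\sigma=uvw$ and $\tau=uv'w'$ of $G$.

The *gadget* $L_\beta$ consists of the torus $\sigma\times\tau$ and the two annuli $\sigma\times[0,3]$ and $\tau\times[0,3]$. We glue $\sigma\times\{3\}$ to $\sigma\times\{u\}$, and $\tau\times\{3\}$ to $\{u\}\times\tau$. The gadget is made of $27$ squares, which we cut into $54$ triangles. Its *boundary circles* are $\sigma\times\{0\}$ and $\tau\times\{0\}$. Let $K$ be the simplicial complex obtained by attaching all gadgets to $G$ along their boundary circles.

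Let $\iota:K\to P$ be a generic map that is linear on simplices. For $n\ge5$ it is an embedding. For $n=4$ it has finitely many double points, each in the interiors of two triangles. We may assume that no three vertices have collinear images under $h\circ\iota$. After shrinking the last $n-2$ coordinates, every triangle is the graph of an affine function of slope at most one over its projection. For a simplex $t$, we abbreviate $h(\iota(t))$ to $h(t)$ and $N_r(\iota(t))$ to $N_r(t)$.

We call certain indices *active* on each triangle. On a torus, $1,2,3$ are all active. On a $\sigma$-annulus only $1$ is active, and on a $\tau$-annulus only $2$ is active.

**Lemma 4.1.** *There are maps $f_1,f_2,f_3:K\to\mathbb R^2$, affine and injective on each triangle, such that*

1. *all three equal $h\circ\iota$ on the boundary circles;*
2. *$f_2=f_3$ on the $\sigma$-annuli, and $f_1=f_3$ on the $\tau$-annuli;*
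3. *each point of the plane lies in $f_i(t)$ for $O(m^4)$ pairs consisting of a triangle $t$ and an index $i$ active on $t$.*

*Proof.* Let $d=h\circ\iota|_G$, a straight-line drawing of $G$. Define the maps on the vertices of $L_\beta$ by the following table, and extend them affinely.

| vertex | $f_1$ | $f_2$ | $f_3$ |
|---|---|---|---|
| $(s,0)$ on a boundary circle | $d(s)$ | $d(s)$ | $d(s)$ |
| $(s,j)$ on the $\sigma$-annulus, $j\ge1$ | $d(s)$ | $d(u)$ | $d(u)$ |
| $(s',j)$ on the $\tau$-annulus, $j\ge1$ | $d(u)$ | $d(s')$ | $d(u)$ |
| $(s,s')$ on the torus | $d(s)$ | $d(s')$ | $d(u)$ |

The table respects the gluings, and properties 1 and 2 hold. If $i$ is active on $t\subset L_\beta$, then $f_i(t)\subset d(\sigma\cup\tau)$. Since no three vertices are collinear, a point lies on at most $m$ edges of the drawing. Each edge occurs in at most $12m^3$ bowties. This gives property 3.

To achieve injectivity, choose a generic simplexwise affine map $f_0$ that extends $d$. Replace each $f_i$ by $(1-\kappa)f_i+\kappa f_0$. The determinant on a triangle is a nonzero polynomial in $\kappa$, so it does not vanish for small $\kappa>0$. Properties 1 and 2 are unaffected, and property 3 persists by Lemma 2.3. ∎

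### 4.2 The metric

Let $\delta,\rho_0>0$ be small. Give every triangle $t$ the weight $\omega(t)=m^{-5}$. Let $\chi_t:M\to[0,1]$ be smooth, equal to $1$ on $N_\delta(t)$, and supported in $N_{2\delta}(t)$. Define
$$\rho=\rho_0+\delta^{2-n}\sum_t\omega(t)\chi_t,\qquad g=\rho^{2/(n-2)}g_0 .\tag{2}$$
Then $d\mathcal H^{n-2}_g=\rho\,d\mathcal H^{n-2}_{g_0}$.

We compare this measure with the probability of meeting a random copy of $K$. Label each vertex of $G$ by itself, and each other vertex of $L_\beta$ by the first entry $u$ of $\beta$. Extending the labels affinely gives a map $\mu=(\mu_1,\dots,\mu_m)$ from $K$ to the standard simplex. At each point, at most three of its coordinates are nonzero. Let $\xi_1,\dots,\xi_m$ be independent and uniform in the ball $B_\delta\subset\mathbb R^n$ of radius $\delta$, and put
$$\iota_\xi(z)=\iota(z)+\sum_v\mu_v(z)\,\xi_v .$$

**Lemma 4.2.** *If $\delta$ is small enough, then for every closed set $E$ and every triangle $t$,*
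$$\Pr[\iota_\xi(t)\text{ meets }E]=O\Big(\delta^{2-n}\,\mathcal H^{n-2}_{g_0}\big(E\cap N_\delta(t)\big)\Big).$$
*Moreover, if $\mathcal H^{n-2}_{g_0}(E)<\infty$, a segment whose ends are independent and uniform in two balls of radius $\delta$ almost surely avoids $E$.*

*Proof.* Some coordinate of $\mu(z)$ is at least $1/3$. So for fixed $z$, the point $\iota_\xi(z)$ lies in a given ball of radius $r$ with probability at most $(3r/\delta)^n$. For small $\delta$, the map $\iota(z)\mapsto\iota_\xi(z)$ is $2$-Lipschitz on each triangle.

Let $B$ be a ball of radius $r\le\delta$. Only the part of $\iota(t)$ within distance $2\delta$ of its centre can be moved into $B$. This part has an $r$-net of $O((\delta/r)^2)$ points. If $\iota_\xi(t)$ meets $B$, then some point of the net is moved into the concentric ball of radius $3r$. This has probability $O((r/\delta)^{n-2})$. Covering $E\cap N_\delta(t)$ by small balls proves the first claim.

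For a segment, the same argument gives probability $O(r^{n-1})$, with a constant that depends on the two balls. The second claim follows because $\mathcal H^{n-1}(E)=0$. ∎

### 4.3 Every map has a large fibre

**Lemma 4.3.** *There is a constant $c_n>0$ such that $\operatorname{waist}(M,g)\ge c_n$ for all sufficiently small $\delta$ and all $\rho_0>0$.*

*Proof.* Let $F:M\to\mathbb R^2$ be continuous, and suppose that all its fibres have $g$-measure at most $W<\infty$. Let $\Omega=\{1,\dots,m\}\times B_\delta$ with the uniform measure. To $a=(v,\xi)$ associate the point $\iota(v)+\xi$. Let $\gamma_{ab}$ be the image under $F$ of the segment between the points associated to $a$ and $b$. By Lemma 4.2, the assumptions of Section 3 hold. Take $p,p'$ from Lemma 3.3, and put $E=F^{-1}(\{p,p'\})$.

With probability at least $1-10/m$, the five samples in Lemma 3.3 have distinct vertices and thus form a bowtie. Each bowtie $\beta$ occurs with probability $m^{-5}$. Given $\beta$, the pair $(\gamma,\gamma')$ is distributed as $(F\iota_\xi(\sigma),F\iota_\xi(\tau))$.

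If $\iota_\xi(L_\beta)$ avoids $E$, these loops satisfy (1) by Lemma 2.2, because $\sigma$ and $\tau$ are homologous in $L_\beta$ to the generators of the torus. Using Lemma 4.2, we obtain
$$\frac1{4800}-\frac{10}m\le m^{-5}\sum_\beta\Pr[\iota_\xi(L_\beta)\text{ meets }E]\le\sum_t\omega(t)\Pr[\iota_\xi(t)\text{ meets }E]=O\big(\mathcal H^{n-2}_g(E)\big).$$
The left side is at least $10^{-4}$, and $\mathcal H_g^{n-2}(E)\le2W$. ∎

### 4.4 A small sweepout

**Lemma 4.4.** *For all sufficiently small $\delta$ and $\rho_0$, we have $\operatorname{width}(M,g)=O(1/m)$.*

*Proof.* We turn $f_1,f_2,f_3$ into maps on $M$ whose fibres near $\iota(K)$ are vertical, and then apply Lemma 2.1.

**Step 1: segments for the double points.** This step is needed only for $n=4$. For each double point $x=\iota(z)=\iota(z')$, choose a point $o_x\in\mathbb R^2$. Draw the six segments from $o_x$ to the points $f_i(z)$ and $f_i(z')$, which we call their *tips*. We choose the points $o_x$ one after another, each outside finitely many lines. In this way, segments for different double points meet in finite sets, and a new segment passes through an earlier intersection point only at its tip. Hence every point lies on at most $12$ segments of which it is not the tip.

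Call the segment $[o_x,f_i(z)]$ active if $i$ is active on the triangle containing $z$. Since $f_i$ is injective on triangles, Lemma 4.1 shows that a point is the tip of $O(m^4)$ active segments. By Lemma 2.3, there is an $\eta>0$ such that

$(*)$ every point is within distance $\eta$ of only $O(m^4)$ active segments and active sets $f_i(t)$.

**Step 2: local models.** For each simplex $t$, we define a PL map $r_t$ from a planar neighbourhood of $h(t)$ to $t$.

- For a vertex, $r_t$ is constant.
- For an edge $e$, project orthogonally to the line through $h(e)$. Then apply the map to $e$ that is constant on a short interval around each end of $h(e)$ and beyond it, and affine in between.
- For a triangle $t$, take a slightly smaller and a slightly larger concentric copy of $h(t)$. On the three trapezoids between them, use the maps $r_e$ of the corresponding edges. If the trapezoids are thin enough, these maps agree near their common sides, where they are constant. On the smaller triangle, extend by coning, sending its centre to the barycentre of $t$.

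Then $r_t=r_{t'}$ near $h(t')$ for every face $t'$ of $t$, and $r_t$ has at most $18$ affine pieces. We can make $h\circ\iota\circ r_t$ as close to the identity as we wish. Put
$$\phi_{i,t}(y)=y+(f_i-h\circ\iota)(r_t(y)).$$
We may thus assume that its image lies within $\eta/2$ of $f_i(t)$. For simplices in the boundary circles, $\phi_{i,t}$ is the identity.

For each double point $x=\iota(z)$ with $z\in t$, modify $\phi_{i,t}$ inside a very small square around $h(x)$. Make it constant, equal to $o_x$, on a smaller concentric square. Interpolate between the two squares with $O(1)$ affine pieces, using the same triangulation for all $i$. We may assume that the images of the new pieces lie within $\eta/2$ of $[o_x,f_i(z)]$. If two of the maps $f_i$ coincide on $t$, the corresponding maps $\phi_{i,t}$ still coincide.

**Step 3: global maps.** Define $F_i=\phi_{i,t}\circ h$ near $\iota(t)$. These definitions agree near common faces and near double points. So they give PL maps on a small polyhedral neighbourhood $U$ of $\iota(K)$.

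Triangulate $M$ smoothly so that $U$, with its linear structure, is a full subcomplex. Extend the $F_i$ to PL maps on $M$. Extend $h|_U$ to a PL map $\bar h$ by choosing generic values at the remaining vertices. Then $\bar h$ has rank two on every $n$-simplex, since $h$ is nonconstant on every $(n-1)$-simplex of $U$. For all small $\varepsilon>0$, the maps $F_i+\varepsilon\bar h$ also have rank two on the $n$-simplices of a common subdivision. By Lemma 2.1,
$$z_p=\langle F_1+\varepsilon\bar h,p\rangle+\langle F_2+\varepsilon\bar h,p\rangle-\langle F_3+\varepsilon\bar h,p\rangle$$
is a sweepout. We fix $\varepsilon$ with $\varepsilon|h|<\eta/2$ on $U$. The sweepout does not depend on $\delta$ or $\rho_0$.

**Step 4: mass.** Let $\delta$ be so small that $F_i=\phi_{i,t}\circ h$ near $N_{2\delta}(t)\subset U$, for every triangle $t$. Let $p$ be generic. In $N_{2\delta}(t)$, the inactive terms of $z_p$ cancel. What remains consists of the vertical planes $h^{-1}(y)$ for which
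$$\phi_{i,t}(y)+\varepsilon y=p$$
with $i$ active on $t$.

Each affine piece contributes at most one solution $y$. By $(*)$, the total number of solutions, over all $t$ and all active $i$, is $O(m^4)$. Since $\iota(t)$ has slope at most one, a vertical plane meets $N_{2\delta}(t)$ in volume $O(\delta^{n-2})$. By (2),
$$\operatorname{mass}_g(z_p)\le\rho_0\operatorname{mass}_{g_0}(z_p)+O(m^{-5}\cdot m^4).$$
The first term is at most $1/m$ for small $\rho_0$. ∎

Combining Lemmas 4.3 and 4.4, taking $m$ large and rescaling, we get:

**Theorem 4.5.** *Let $(M,g_0)$ be a closed connected Riemannian manifold of dimension $n\ge4$. For every $\Lambda>0$, there is a smooth metric $g$ conformal to $g_0$ with $\operatorname{waist}(M,g)\ge1$ and $\operatorname{width}(M,g)\le1/\Lambda$.*

## 5 Manifolds of dimension three

In $\mathbb R^3$, generic gadgets intersect along curves, and Step 1 above has no analogue. We instead construct a $3$-manifold in which they are embedded. For this, we attach the gadgets to separate copies of the triangles of $G$.

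### 5.1 Separating the triangles

Place the vertices of $G$ in $\mathbb R^3$ with no four coplanar. For a triangular cycle $\sigma$, let $|\sigma|$ be the flat triangle that it bounds. Let $Y$ be the union of the edges of $G$ and all intersections $|\sigma|\cap|\sigma'|$ of distinct triangles. It is a finite polygonal graph. Choose coordinates generically, so that $h$ is at most two-to-one on $Y$ and no three vertices of $G$ have collinear projections.

A point $x\in\mathbb R^3$ lies in at most $\binom m2$ of the triangles. Indeed, every triangle containing $x$ has a side whose line avoids $x$, and this side together with $x$ determines the triangle. So each point of the plane lies in at most $m^2$ of the sets $h(Y\cap|\sigma|)$.

Let $R_\sigma$ be a thin polygonal regular neighbourhood of $Y\cap|\sigma|$ in $|\sigma|$. Its boundary consists of $\sigma$ and a union $I_\sigma$ of polygons disjoint from $Y$. Fix a short generic vector $\nu$, and define
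$$S_\sigma=R_\sigma\ \cup\ \big(I_\sigma+[0,1]\nu\big)\ \cup\ (R_\sigma+\nu).$$
This is an embedded surface in which $\sigma$ is homologous to $\sigma+\nu$. Its *plates* are $R_\sigma$, $R_\sigma+\nu$, and the parallelograms over the edges of $I_\sigma$. By Lemma 2.3, if the $R_\sigma$ are thin and $\nu$ is short, then

$(**)$ each point of the plane lies in the projections of at most $4m^2$ plates.

Now let $K$ be the following abstract complex. Attach each $S_\sigma$ to $G$ along $\sigma$. Then attach each gadget $L_\beta$ along the circles $\sigma+\nu\subset S_\sigma$ and $\tau+\nu\subset S_\tau$. Let $Z$ be the quotient of $K$ in which points of the different $R_\sigma$ are identified when they coincide in $\mathbb R^3$. No other identifications are made.

**Lemma 5.1.** *After each gadget triangle is subdivided regularly into $k^2$ triangles, for some $k$, the given positions of the surfaces $S_\sigma$ extend to a locally injective map $j:Z\to\mathbb R^3$ that is linear on the small triangles.*

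*Proof.* On the union of the $S_\sigma$, the map is locally injective by construction.

Embed the torus of a gadget as a ring of three prisms with triangular cross-section. One generator is the innermost triangle, which bounds a flat disc outside the ring. The other bounds a flat cross-section inside it. These two discs meet in one point. Map the last layer of each annulus onto a collar of the corresponding disc.

Map the first layer of an annulus attached along $\sigma+\nu$ onto a truncated cone over $\sigma+\nu$. For the different annuli attached there, use distinct apexes on one normal ray through the centre of $|\sigma|+\nu$. These cones meet each other and $R_\sigma+\nu$ only along $\sigma+\nu$.

The middle layer must join two given triangles. Move a triangle along a long, slowly turning smooth arc, keeping it normal to the arc and changing its shape slowly. Let the arc leave the truncated cone in the direction away from its base. It may reach the flat collar from either side, so we can match the orientations. Self-intersections of this tube do not matter.

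We obtain a piecewise smooth immersion of $Z$. For large $k$, its secant map on the subdivision is again an immersion [13, Sections 8–9], and hence is locally injective. ∎

Perturb the gadget vertices off the boundary circles so that $h\circ j$ is injective on every small triangle. Then shrink the third coordinate until all small triangles and plates have slope at most one.

### 5.2 The manifold

Fix a metric on $Z$, and choose $\ell>0$ such that $j$ is injective on sets of diameter at most $2\ell$. By compactness, there is an $r>0$ such that points at distance between $\ell/2$ and $2\ell$ have images more than $2r$ apart. Let $P$ be the set of pairs $(z,x)\in Z\times\mathbb R^3$ with $|x-j(z)|<r$, where $(z,x)$ and $(z',x)$ are identified if $\operatorname{dist}(z,z')<\ell$. In that case the distance is less than $\ell/2$, so this is a closed equivalence relation.

The map $(z,x)\mapsto x$ is a local homeomorphism. It makes $P$ an oriented flat $3$-manifold, in which $Z$ is embedded by $z\mapsto(z,j(z))$. The projection $h$ and translations by short vectors are defined near $Z$ in $P$. Let $M$ be the double of a compact connected smooth neighbourhood of $Z$ in $P$. Give it a metric $g_0$ that agrees with the flat metric near $Z$, and let $\iota:K\to M$ be the resulting map.

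**Theorem 5.2.** *For every $\Lambda>0$, there is a closed oriented Riemannian $3$-manifold with waist at least $1$ and width at most $1/\Lambda$.*

*Proof.* Put $K_\beta=L_\beta\cup S_\sigma\cup S_\tau$. Define $g$ by (2), where $t$ now runs over the small gadget triangles and the plates, and
$$\omega(t)=m^{-5}\,\#\{\beta:t\subset K_\beta\}.$$
Gadget triangles have weight $m^{-5}$, and plates have weight at most $12m^{-3}$.

*The waist.* On $S_\sigma$, let $\mu$ be the barycentric coordinates of $|\sigma|$, extended to be constant in the direction $\nu$. On the gadgets, define $\mu$ as before, prior to subdividing. The proof of Lemma 4.2 uses only that $t$ is flat and that $\mu$ is affine on $t$ with at most three nonzero coordinates. So it applies to plates as well. The cycles $\sigma,\tau\subset G$ are homologous in $K_\beta$ to the generators of the torus. Hence the proof of Lemma 4.3 applies with $K_\beta$ in place of $L_\beta$. It bounds the waist below by an absolute constant.

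*The width.* Define $f_1,f_2,f_3$ on the unsubdivided gadgets as in Lemma 4.1, using the translated drawing $d+h(\nu)$. These maps are injective on the original triangles, so the subdivision increases the count in property 3 by a factor of at most six. There are no double points on the gadgets. Near the boundary circles, the local models in the proof of Lemma 4.4 equal $h$. We can therefore set $F_i=h$ near all the surfaces $S_\sigma$, and continue as in that proof.

The gadget triangles contribute $O(1/m)$ to the mass, as before. Near a plate, $z_p$ is the single vertical line over $p/(1+\varepsilon)$. By $(**)$ and Lemma 2.3, the plates contribute $O(m^2\cdot m^{-3})$ for small $\delta$. So the width is $O(1/m)$. Taking $m$ large and rescaling completes the proof. ∎

## 6 Topological overlap and skeleta

The *$q$-overlap* of a finite simplicial complex is the least $k$ for which it has a continuous map to $\mathbb R^q$ whose fibres each meet at most $k$ closed simplices. Following Hume [12], let $\mathrm{sTO}^q_X(r)$ be the largest $q$-overlap of a subcomplex of $X$ with at most $r$ vertices. He asked whether this function can have different growth for a bounded degree complex $X$ and for its $q$-skeleton $X^{\le q}$.

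In this section, constants depend only on $q$. Cochains have coefficients in $\mathbb Z_2$, and the size of a cochain is the size of its support. We use the cosystolic expanders of Evra and Kaufman [5]. These are $q$-dimensional complexes $A$ of bounded degree, with an arbitrarily large number $N$ of vertices, such that for some constants $c_0,C_0>0$:

- for $0\le j<q$, every $j$-cocycle of size less than $c_0N$ is a coboundary (for $j=0$, it is zero);
- for $1\le j\le q$, every $j$-coboundary of size $k$ has a primitive of size at most $C_0k$.

The next lemma is what the proof of Gromov's overlap theorem gives [8, 4]. We recall the argument because we need the parity statement.

**Lemma 6.1.** *There is a constant $c>0$ with the following property. For every generic PL map $F:A\to\mathbb R^q$, some point $p\notin F(A^{\le q-1})$ has an odd number of preimages in each of at least $cN$ $q$-simplices, provided that $N$ is large.*

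*Proof.* Triangulate $S^q=\mathbb R^q\cup\{\infty\}$ finely and in general position with respect to $F$. For an $i$-simplex $s$, let $I(s)$ be the $(q-i)$-cochain of its intersection numbers with the images of the simplices of $A$. Then $\delta I(s)=I(\partial s)$.

By genericity, the images of $q+1$ pairwise disjoint simplices of $A^{\le q-1}$ have no common point. Since the degree is bounded and the triangulation is fine, $I(s)$ has size $O(1)$ for $i\ge1$. For a vertex $p$, the cochain $I(p)$ is a coboundary, because $p$ can be joined to a vertex outside $F(A)$.

Let $k$ be the largest size of such an $I(p)$. If $k+1$ is at most a sufficiently small multiple of $N$, we can construct cochains $H(s)$ of size $O(k+1)$ with
$$\delta H(s)=I(s)+H(\partial s),$$
by induction on $\dim s$. Indeed, for $\dim s\ge1$ the right side is a cocycle of size $O(k+1)$, and hence a coboundary. For $\dim s=q$, it is zero. Summing over all $q$-simplices gives $\sum_sI(s)=0$. But this sum takes the value $1$ on every vertex of $A$, a contradiction. ∎

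**Theorem 6.2.** *For every $q\ge3$, there is a $(q+1)$-dimensional simplicial complex $X$ of bounded degree such that $\mathrm{sTO}^q_{X^{\le q}}$ is bounded, while $\limsup_{r\to\infty}\mathrm{sTO}^q_X(r)/r>0$.*

*Proof.* Attach a $(q+1)$-cell to $\partial\Delta^q\cong S^{q-1}$ along the $(q-3)$-fold suspension of the Hopf map. Fix a finite $(q+1)$-dimensional simplicial complex $T\supset\partial\Delta^q$ that is homotopy equivalent to this space relative to $\partial\Delta^q$. By cellular approximation, $T^{\le q}$ retracts onto $\partial\Delta^q$. The Steenrod square
$$Sq^2:H^{q-1}(T;\mathbb Z_2)\to H^{q+1}(T;\mathbb Z_2)$$
is an isomorphism [11, Section 4.L].

Let $\hat A$ be obtained from $A$ by replacing each $q$-simplex $s$ with a copy $T_s$ of $T$, attached along $\partial s$. It has bounded degree and $O(N)$ vertices. Let $X$ be the disjoint union of the complexes $\hat A$ for a sequence $N\to\infty$.

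The $q$-skeleton of $\hat A$ retracts onto $A^{\le q-1}$, with $T_s^{\le q}$ going to $\partial s$. Compose this retraction with a generic simplexwise linear map to $\mathbb R^q$. As in Lemma 6.1, each fibre meets only boundedly many simplices. This proves the first claim.

Now let $F:\hat A\to\mathbb R^q$ be continuous. By Lemma 2.3, we may replace it with a generic PL map without increasing the largest number of simplices met by a fibre. Extend its restriction to $A^{\le q-1}$ generically over $A$, and take $p$ from Lemma 6.1. For at least $cN$ simplices $s$, the map $F:\partial s\to\mathbb R^q\setminus\{p\}\simeq S^{q-1}$ has odd degree.

If $F(T_s)$ avoided $p$ for such an $s$, the generator of $H^{q-1}(S^{q-1};\mathbb Z_2)$ would pull back to a nonzero class of $T_s$ annihilated by $Sq^2$. This is impossible. Since $p\notin F(A^{\le q-1})$, the fibre over $p$ meets at least $cN$ distinct simplices. ∎

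## 7 Discussion

### 7.1 Limitations

Our metrics come with no uniform curvature bounds. In dimension three we also do not control the topology. We do not know whether the ratio of waist to width is bounded over all metrics on $S^3$.

Theorems 4.5 and 5.2 concern codimension two only. Theorem 6.2 does not yield a Riemannian counterpart in higher codimension. The Hopf map forces a fibre to meet a cell, but it does not force the intersection to have positive volume.

### 7.2 Summary

We showed that the waist cannot be bounded in terms of the width in codimension two, and that $q$-overlap is not determined by the $q$-skeleton for $q\ge3$. In both cases, the fibres of a map obey a constraint that general families of cycles do not. The first constraint is the quadratic relation (1), and the second is the vanishing of a Steenrod square. Consequently, a lower bound for fibres that treats them only as a family of cycles can lose an arbitrarily large factor.

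## References

[1] A. Akopyan, A. Hubard, R. Karasev. Lower and upper bounds for the waists of different spaces. arXiv:1612.06926.

[2] F. Almgren. The homotopy groups of the integral cycle groups. *Topology* 1 (1962).

[3] G. Chambers, Y. Liokumovich. Existence of minimal hypersurfaces in complete manifolds of finite volume. *Invent. Math.* 219 (2020).

[4] D. Dotterrer, T. Kaufman, U. Wagner. On expansion and topological overlap. *Geom. Dedicata* 195 (2018).

[5] S. Evra, T. Kaufman. Bounded degree cosystolic expanders of every dimension. *J. Amer. Math. Soc.* 37 (2024).

[6] M. Freedman, V. Krushkal, P. Teichner. Van Kampen's embedding obstruction is incomplete for 2-complexes in $\mathbb R^4$. *Math. Res. Lett.* 1 (1994).

[7] M. Gromov. Filling Riemannian manifolds. *J. Differential Geom.* 18 (1983).

[8] M. Gromov. Singularities, expanders and topology of maps. Part 2. *Geom. Funct. Anal.* 20 (2010).

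[9] M. Gromov. Morse spectra, homology measures and parametric packing problems. arXiv:1710.03616.

[10] L. Guth. The width-volume inequality. *Geom. Funct. Anal.* 17 (2007).

[11] A. Hatcher. *Algebraic Topology*. Cambridge University Press, 2002.

[12] D. Hume. Topological expanders, coarse geometry and thick embeddings of complexes. arXiv:2411.13294.

[13] J. Munkres. *Elementary Differential Topology*. Princeton University Press, 1966.

[14] A. Nabutovsky, R. Rotman, S. Sabourau. Sweepouts of closed Riemannian manifolds. arXiv:2007.14954.

[15] J. Pitts. *Existence and Regularity of Minimal Surfaces on Riemannian Manifolds*. Princeton University Press, 1981.
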